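\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{end}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\newcommand{\too}{\longrightarrow}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
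\newcommand{\RG}{R\Gamma_{\mathfrak{m}}}

\title[The fundamental theorem and complete intersections]{The fundamental theorem detects regularity\\ of complete intersections,\\ in every dimension and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a noetherian locally complete intersection ring is regular as soon as it is $K_2$-regular. There is no restriction on the dimension, the characteristic or the residue fields, and the bound $2$ is optimal. More precisely, it suffices that the Nil terms of the fundamental theorem vanish in two positive degrees of different parity. This answers Vorst's question for complete intersections, including in mixed characteristic, with a bound that does not depend on the dimension. The same method shows that $NK_n(\bbZ[G])$ surjects onto $H_{n-1}(G;\bbZ)$ for every finite group $G$ and every $n\geq 2$.
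\end{abstract}
\maketitle

\section{Statement of results}
For a ring $A$, let $NK_n(A)$ be the cokernel of $K_n(A)\to K_n(A[t])$. The fundamental theorem of Bass and Quillen is the decomposition
\begin{equation}\label{eq:fundamental}
K_n(A[t,t^{-1}])\simeq K_n(A)\oplus K_{n-1}(A)\oplus NK_n(A)\oplus NK_n(A)\,;
\end{equation}
see \cite[\S V.8]{Weibel}. Tabuada \cite{Tabuada} showed that the analogous formula, without the last two summands, holds for every invariant of dg categories which is derived Morita invariant, localizing and $\bbA^1$-homotopy invariant. Algebraic $K$-theory has only the first two properties, so one would like to know for which rings it obeys the short formula. In degree $n$, this happens exactly when $NK_n(A)=0$.

Recall the following terminology. A commutative noetherian ring $A$ is:
\begin{itemize}
\item[(i)] {\em $K_n$-regular} if $K_n(A)\to K_n(A[t_1,\ldots,t_r])$ is bijective for every $r$;
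\item[(ii)] a {\em locally complete intersection} if the completion of each of its local rings is the quotient of a regular local ring by a regular sequence.
\end{itemize}
Regular rings are $K_n$-regular for all $n$. Vorst \cite{Vorst} conjectured that, conversely, a $K_{d+1}$-regular algebra of dimension $d$, essentially of finite type over a field, is regular. The same question for all excellent rings is \cite[Question~D]{KST}. For complete intersections we prove a much stronger statement.

\begin{theorem}\label{thm:main}
Let $A$ be a commutative noetherian ring which is a locally complete intersection. The following conditions are equivalent:
\begin{itemize}
\item[(a)] $A$ is regular;
\item[(b)] $A$ is $K_2$-regular;
\item[(c)] $NK_r(A)=NK_s(A)=0$ for some odd $r\geq 1$ and some even $s\geq 2$.
\end{itemize}
\end{theorem}
The bound in (b) cannot be lowered, since the node $k[x,y]/(xy)$ over a field $k$ is $K_1$-regular; see \cite{Vorst}. Theorem~\ref{thm:main} follows from the next result, which says in which degrees a given singularity is seen. It applies also to rings that are not complete intersections, or even Cohen--Macaulay.

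\begin{theorem}\label{thm:local}
Let $A$ be a commutative noetherian ring and $\fp$ a prime ideal such that $A_\fq$ is regular for every prime $\fq\subsetneq\fp$. Assume that the completion of $A_\fp$ is isomorphic to $Q/(f)$, where $Q$ is a noetherian local ring and $f\in\fm_Q^2$ is a non-zero-divisor. Then
$$NK_n(A)\neq 0\qquad\text{for every } n\geq 1 \text{ with } n\not\equiv \depth A_\fp \pmod 2\,.$$
\end{theorem}

Vorst's conjecture was proved in characteristic zero by Corti\~nas, Haesemeyer and Weibel \cite{CHW}. Over perfect fields of characteristic $p$ it was proved by Geisser and Hesselholt \cite{GH} assuming resolution of singularities, and unconditionally by Kerz, Strunk and Tamme \cite{KST}. The latter authors also treat imperfect residue fields, with a bound that grows with the degree of imperfection. In mixed characteristic they treat excellent rings of dimension at most one whose residue fields at maximal ideals are perfect of characteristic $p>2$.

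The closest earlier results concern complete intersections of finite type over a field of characteristic zero. For these, Haesemeyer and Weibel \cite{HW} lowered the bound $d+1$ to $d/2+1$, and Shen \cite{Shen} then proved the implication (b)$\Rightarrow$(a). A similar theorem for toric varieties is in \cite{HHW}. These works rely on $cdh$-descent, on resolution of singularities, and on the Du Bois complexes. To our knowledge, Theorem~\ref{thm:main} is new in positive and in mixed characteristic, already for hypersurfaces. We do not settle Vorst's question for arbitrary noetherian rings: the hypothesis on the completion in Theorem~\ref{thm:local} is essential to our argument.

The proof uses none of the tools just mentioned. An element $x\in\Ext^{-j}(P,P)$, with $P$ a perfect complex and $j\geq 1$, defines a class in $NK_{j+1}$; see \S\ref{sec:Nil}. Every natural transformation $\theta\colon\id\to\Sigma^a$ defines a linear form on these classes, which sends $x$ to the trace of $\theta_P\circ x$ in local cohomology; see \S\ref{sec:traces}. A hypersurface section carries such a transformation of degree two, none of whose powers vanishes on the residue field. A suitable power makes up for the whole depth of the ring, and this is why the dimension disappears from the bound; see \S\ref{sec:proof}.

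The degree two transformation is the cohomology operator of Gulliksen \cite{Gulliksen} and Eisenbud \cite{Eisenbud}. Traces of nilpotent endomorphisms were used as obstructions to regularity by Lenzing \cite{Lenzing}, and our linear forms are akin to the semiregularity maps of Buchweitz and Flenner \cite{BF}. The parity condition in (c) parallels a theorem of Avramov and Iyengar \cite{AI} on Hochschild homology.

The method also applies to noncommutative rings, as the following result illustrates.

\begin{theorem}\label{thm:groups}
Let $G$ be a finite group and $R$ a commutative ring. For every $n\geq 2$ there is a surjective homomorphism $NK_n(R[G])\to H_{n-1}(G;R)$.
\end{theorem}
A non-trivial finite group has non-zero integral homology in infinitely many degrees \cite{Swan}. Hence $NK_n(\bbZ[G])\neq 0$ for infinitely many $n$ whenever $G\neq 1$.

\section{Nil groups with supports}\label{sec:Nil}
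In this section we construct the classes which will turn out to be non-zero. Throughout, $\cC$ is a small idempotent complete stable $\infty$-category, and $K$ is non-connective $K$-theory. Tensor products of complexes are derived, and $\pi_j$ denotes homology in homological degree $j$. We write $\End(P)$ for the endomorphism spectrum of an object $P$, so that $\pi_j\End(P)=\Ext^{-j}(P,P)$. For a noetherian local ring $(B,\fm)$, let $\Perf_\fm(B)\subset\Perf(B)$ be the category of perfect complexes supported at $\fm$.

Let $\Nil(\cC)$ be the stable $\infty$-category of pairs $(P,x)$, where $P\in\cC$ and $x\colon P\to P$ is nilpotent in the homotopy category. The functor $P\mapsto(P,0)$ is a section of the forgetful functor. We thus have a splitting, natural in $\cC$,
$$K(\Nil(\cC))\simeq K(\cC)\oplus N(\cC)\,,$$
and we put $N_j(\cC):=\pi_jN(\cC)$.

For a ring $\Lambda$, letting $t$ act by $x$ identifies $\Nil(\Perf(\Lambda))$ with the kernel of
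$$\Perf(\Lambda[t])\too\Perf(\Lambda[t,t^{-1}])\,.$$
Indeed, a pair $(P,x)$ is the cone of $t-x$ on $P[t]$, so it lies in the kernel. Conversely, the kernel is the thick subcategory generated by $\Lambda[t]/(t)=(\Lambda,0)$; see \cite{Neeman}. This kernel is the first term of the exact sequence studied in \cite[\S4]{Tabuada}.

\begin{proposition}\label{prop:Nil}
Let $j\geq 0$.
\begin{itemize}
\item[(a)] For every ring $\Lambda$ we have $N_j(\Perf(\Lambda))\simeq NK_{j+1}(\Lambda)$.
\item[(b)] Let $(B,\fm)$ be a noetherian local ring whose punctured spectrum is regular. Then $N_j(\Perf_\fm(B))\to N_j(\Perf(B))$ is bijective.
\end{itemize}
\end{proposition}
\begin{proof}
By the localization theorem for the element $t$, the group $K_j(\Nil(\Perf(\Lambda)))$ is the $j$-th $K$-group of the exact category of nilpotent endomorphisms of finitely generated projective $\Lambda$-modules. Item (a) is then the classical isomorphism $\Nil_j(\Lambda)\simeq NK_{j+1}(\Lambda)$; see \cite[\S\S V.7--V.8]{Weibel}.

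For (b), let $U$ be the punctured spectrum. The category $\Nil(\Perf_\fm(B))$ consists of the perfect $B[t]$-complexes supported on $V(\fm,t)$. By \cite[Theorem~7.4]{TT} we have two fiber sequences
$$
\begin{array}{ccccc}
K(\Perf_\fm(B))&\too&K(B)&\too&K(U)\\
\downarrow&&\downarrow&&\downarrow\\
K(\Nil(\Perf_\fm(B)))&\too&K(\Nil(\Perf(B)))&\too&K(U[t]\text{ on }V(t))\,,
\end{array}
$$
where the vertical maps are the push-forwards along $t=0$. Since $U$ is regular, the right vertical map is an equivalence by d\'evissage. Hence the left and middle vertical maps have the same cofiber.
\end{proof}

\begin{definition}\label{def:class}
Let $P\in\cC$, $j\geq 0$ and $x\in\pi_j\End(P)$. If $j=0$, assume that $x$ is nilpotent. Represent $x$ by a pointed map
$$S^j\too\Omega^\infty\End(P)\qquad y\mapsto x_y\,.$$
All the endomorphisms $x_y$ are nilpotent; for $j\geq 1$ this is because the sphere is connected, so that they are homotopic to zero. Therefore $y\mapsto(P,x_y)$ is a map from $S^j$ to the space of objects of $\Nil(\cC)$. Composing with the canonical map to $\Omega^\infty K(\Nil(\cC))$ and subtracting the constant map with value $(P,0)$, we get an element of $K_j(\Nil(\cC))$. The underlying family of objects of $\cC$ is constant, so this element lies in $N_j(\cC)$. We denote it by
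$$[P,x]\in N_j(\cC)\,.$$
\end{definition}
An exact functor $F$ clearly sends $[P,x]$ to $[F(P),F(x)]$.

\section{Traces}\label{sec:traces}
In this section we construct linear forms on the groups $N_j$. The topological Hochschild homology $THH(\cC)$ is the realization of the cyclic bar construction on the mapping spectra of $\cC$. Its $0$-simplices provide maps
$$c_P\colon\End(P)\too THH(\cC)\qquad P\in\cC\,.$$
We use the following three standard facts.
\begin{itemize}
\item[(T1)] There is a trace map $\tr\colon K(\Nil(\cC))\to THH(\cC)$ which sends a family of objects of the form $y\mapsto(P,x_y)$ to the family $y\mapsto c_P(x_y)$. This is the trace on the $K$-theory of endomorphisms; see \cite{DM,HNS}. It is the composite of three maps: the Dennis trace of $\Nil(\cC)$ (see \cite[\S10]{BGT}), which sends an object to its identity; multiplication by the natural endomorphism $t$ of the identity functor of $\Nil(\cC)$; and the map induced by the forgetful functor.
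\item[(T2)] A natural transformation $\theta\colon\id\to\Sigma^a$ of exact endofunctors of $\cC$ is a map from the diagonal bimodule to its $a$-fold suspension. It therefore induces a map $\theta_*\colon THH(\cC)\to\Sigma^aTHH(\cC)$, with $\theta_*c_P(x)=c_P(\theta_P\circ x)$.
\item[(T3)] If $\cC$ is linear over a commutative ring $R$, there is a natural map from $THH(\cC)$ to the Hochschild complex $HH(\cC/R)$. For a flat $R$-algebra $\Lambda$, Morita invariance gives $HH(\Perf(\Lambda)/R)\simeq HH(\Lambda/R;\Lambda)$. Under this equivalence $c_P$ becomes the map
$$\End(P)\simeq P^\vee\otimes_\Lambda P\simeq HH(\Lambda/R;P\otimes_RP^\vee)\too HH(\Lambda/R;\Lambda)$$
induced by evaluation, where $P^\vee=\RHom_\Lambda(P,\Lambda)$. For $\Lambda=R$ this is the evaluation map $P^\vee\otimes_RP\to R$.
\end{itemize}
By (T1) and Definition~\ref{def:class}, we have
\begin{equation}\label{eq:trace}
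\tr[P,x]=c_P(x)\in\pi_jTHH(\cC)\,.
\end{equation}

Now let $(B,\fm)$ be a noetherian local ring. Call a complex {\em torsion} if its homology is supported at $\fm$. Every map from a torsion complex to $B$ lifts uniquely to the local cohomology complex $\RG B$. In particular, for $P\in\Perf_\fm(B)$ the evaluation map lifts to
$$\Tr\colon\End(P)\simeq P^\vee\otimes_BP\too\RG B\,.$$

\begin{proposition}\label{prop:form}
Let $\theta\colon\id\to\Sigma^a$ be a natural transformation of exact endofunctors of $\Perf_\fm(B)$. For every $j\geq 0$ there is a homomorphism
$$\lambda_\theta\colon N_j(\Perf_\fm(B))\too H^{a-j}_\fm(B)\qquad\text{with}\qquad\lambda_\theta[P,x]=\Tr(\theta_P\circ x)\,.$$
\end{proposition}
\begin{proof}
Put $\cC=\Perf_\fm(B)$. The complex $HH(\cC/B)$ is a colimit of tensor products over $B$ of torsion complexes, so it is torsion. Hence the map
$$HH(\cC/B)\too HH(\Perf(B)/B)\simeq B$$
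lifts uniquely to $\RG B$. By (T3) and the uniqueness of lifts, the composite of this lift with $c_P$ is $\Tr$. Let $\lambda_\theta$ be the map induced on $\pi_j$ by
$$N(\cC)\stackrel{\tr}{\too}THH(\cC)\stackrel{\theta_*}{\too}\Sigma^aTHH(\cC)\too\Sigma^aHH(\cC/B)\too\Sigma^a\RG B\,.$$
The formula follows from \eqref{eq:trace} and (T2).
\end{proof}
Note that $\theta$ need not be $B$-linear as a natural transformation, because we apply it before passing to $HH(\cC/B)$.

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:local}}\label{sec:proof}
We first construct the natural transformations to which Proposition~\ref{prop:form} will be applied. We write $\cD(B)$ for the derived $\infty$-category of $B$.

\begin{lemma}\label{lem:operator}
Let $B=Q/(f)$, where $Q$ is a noetherian local ring with residue field $k$ and $f\in\fm_Q^2$ is a non-zero-divisor. There is a natural transformation $\chi\colon\id\to\Sigma^2$ of exact endofunctors of $\cD(B)$ such that
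$$\chi_k^i\neq 0\in\Ext_B^{2i}(k,k)\qquad\text{for every } i\geq 0\,.$$
In particular, $B$ is not regular.
\end{lemma}
\begin{proof}
The derived ring $B\otimes_QB$ has homology $B$ in degree $0$, homology $(f)/(f^2)\simeq B$ in degree $1$, and no other homology. Its Postnikov triangle is therefore a triangle of bimodules
$$\Sigma B\too B\otimes_QB\too B\too\Sigma^2B\,.$$
Tensoring with the last map defines $\chi$. For every $M\in\cD(B)$ we get a triangle
$$\Sigma M\too B\otimes_QM\too M\stackrel{\chi_M}{\too}\Sigma^2M\,.$$
Taking $M=k$ and mapping into $k$, we obtain the long exact sequence
$$\Ext_B^{n-2}(k,k)\stackrel{\chi_k}{\too}\Ext_B^n(k,k)\too\Ext_Q^n(k,k)\too\Ext_B^{n-1}(k,k)\stackrel{\chi_k}{\too}\Ext_B^{n+1}(k,k)\,.$$
Let $b_n$ and $q_n$ be the dimensions of $\Ext_B^n(k,k)$ and $\Ext_Q^n(k,k)$. Let $e_n$ be the dimension of the kernel of $\chi_k$ on $\Ext_B^n(k,k)$. Exactness gives
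$$q_n=b_n-b_{n-2}+e_{n-2}+e_{n-1}\,.$$
On the other hand, since $f\in\fm_Q^2$ is a non-zero-divisor, the Poincar\'e series satisfy the classical relation $\sum q_nz^n=(1-z^2)\sum b_nz^n$; see \cite[Proposition~3.3.5]{Avramov}. Hence $e_n=0$ for all $n$. Multiplication by $\chi_k$ is thus injective, and no power of $\chi_k$ vanishes.
\end{proof}

The next lemma produces an endomorphism on which the linear form is non-zero.

\begin{lemma}\label{lem:key}
Let $(B,\fm,k)$ be a noetherian local ring of depth $\delta$ which is not regular. Let $j\geq 0$ and $a=\delta+j$. Let $\theta\colon\id\to\Sigma^a$ be a natural transformation on $\cD(B)$ with $\theta_k\neq 0$. Then there exist $P\in\Perf_\fm(B)$ and $x\in\pi_j\End(P)$ such that
$$\Tr(\theta_P\circ x)\neq 0\in H^\delta_\fm(B)\,.$$
If $j=0$, we may moreover take $x^2=0$.
\end{lemma}
\begin{proof}
All tensor products in this proof are over $B$. Let $\mu\colon k\otimes k\to k$ be the multiplication map. Under the adjunction
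$$\Hom_{\cD(B)}(k,\Sigma^ak)\simeq\Hom_{\cD(k)}(k\otimes k,\Sigma^ak)\,,$$
the map $\theta_k$ corresponds to $\mu\circ(\id\otimes\theta_k)$. A non-zero map in the derived category of a field is non-zero on homology. So there is $z_0\in\pi_a(k\otimes k)$ with
\begin{equation}\label{eq:c}
c:=\mu(\id\otimes\theta_k)(z_0)\neq 0\in k\,.
\end{equation}
The category of torsion complexes is compactly generated by $\Perf_\fm(B)$; see \cite{Neeman,TT}. Hence $k$ is a filtered colimit of objects of $\Perf_\fm(B)$. We can therefore find $P\in\Perf_\fm(B)$, a map $\alpha\colon P\to k$ and an element $z\in\pi_a(k\otimes P)$ with $(\id\otimes\alpha)(z)=z_0$.

Since $B$ has depth $\delta$, the groups $H^i_\fm(B)$ vanish for $i<\delta$, and
$$\Ext_B^\delta(k,B)\simeq\Hom_B(k,H^\delta_\fm(B))\neq 0\,.$$
Choose a non-zero element $s\colon\Sigma^{-\delta}k\to B$ of this group. Its lift $\tilde s\colon\Sigma^{-\delta}k\to\RG B$ induces an injection $k\to H^\delta_\fm(B)$. Let
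$$\sigma\colon\Sigma^{-\delta}k\too\RHom_B(k,B)$$
be the map adjoint to $s\circ\mu\colon\Sigma^{-\delta}k\otimes k\to B$.

We regard $z$ as an element of $\pi_j(\Sigma^{-\delta}k\otimes P)$, and define $x$ to be its image under
\begin{equation}\label{eq:x}
\Sigma^{-\delta}k\otimes P\stackrel{\sigma\otimes\id}{\too}\RHom_B(k,B)\otimes P\stackrel{\alpha^\vee\otimes\id}{\too}P^\vee\otimes P\simeq\End(P)\,.
\end{equation}
By the definition of $\sigma$, the composite of \eqref{eq:x} with the evaluation map to $B$ is $s\circ\mu\circ(\id\otimes\alpha)$. Since $\Sigma^{-\delta}k\otimes P$ is torsion, the composite of \eqref{eq:x} with $\Tr$ is then $\tilde s\circ\mu\circ(\id\otimes\alpha)$.

Composition with $\theta_P$ on $\End(P)$ corresponds to $\id\otimes\theta_P$ on $P^\vee\otimes P$. It commutes with \eqref{eq:x}, which acts only on the first tensor factor. Moreover, $\alpha\circ\theta_P=\theta_k\circ\alpha$ by naturality. Up to sign, we obtain
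$$\Tr(\theta_P\circ x)=\tilde s\,\mu\,(\id\otimes\alpha)(\id\otimes\theta_P)(z)=\tilde s\,\mu\,(\id\otimes\theta_k)(z_0)=\tilde s(c)\,.$$
This is non-zero by \eqref{eq:c} and the injectivity of $\tilde s$.

Finally, let $j=0$. As $P$ is perfect, the middle term of \eqref{eq:x} is $\RHom_B(k,P)$, and the second map of \eqref{eq:x} is precomposition with $\alpha$. Hence $x=\beta\circ\alpha$ for some $\beta\colon k\to P$. The endomorphism $\alpha\circ\beta$ of $k$ is either zero or invertible. If it were invertible, $k$ would be a retract of $P$, hence perfect, and $B$ would be regular. So $\alpha\circ\beta=0$, and $x^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $(B,\fm)$ be the completion of $A_\fp$. Its depth $\delta$ is that of $A_\fp$. Let $n\geq 1$ with $n\not\equiv\delta\pmod 2$, and put $j=n-1$. Then $\delta+j=2i$ for some $i\geq 0$.

By Lemma~\ref{lem:operator}, we may apply Lemma~\ref{lem:key} to $B$ and $\theta=\chi^i$. We obtain $P\in\Perf_\fm(B)$ and $x\in\pi_j\End(P)$, with $x^2=0$ if $j=0$. For every unit $u\in B$, Proposition~\ref{prop:form} gives
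$$\lambda_\theta[P,ux]=u\cdot\Tr(\theta_P\circ x)\neq 0\,.$$
Hence $[P,ux]\neq 0$ in $N_j(\Perf_\fm(B))$.

Completion is an $A_\fp$-linear equivalence between the categories of perfect complexes over $A_\fp$ and over $B$ which are supported at the closed point; see \cite[Theorem~2.6.3]{TT}. We may thus regard $(P,x)$ as defined over $A_\fp$. The punctured spectrum of $A_\fp$ is regular by hypothesis, so Proposition~\ref{prop:Nil}(b) shows that
\begin{equation}\label{eq:nonzero}
[P,ux]\neq 0\in N_j(\Perf(A_\fp))\qquad\text{for every } u\in A\setminus\fp\,.
\end{equation}

It remains to pass from $A_\fp$ to $A$. Represent $P$ by a bounded complex of finitely generated free $A_\fp$-modules. Multiplying its differentials by units does not change its isomorphism class. By clearing denominators we therefore find $P'\in\Perf(A)$ with $P'_\fp\simeq P$. Since $\pi_j\End(P')_\fp\simeq\pi_j\End(P)$, there are $u\in A\setminus\fp$ and $x'\in\pi_j\End(P')$ such that $x'$ localizes to $ux$. If $j=0$, we multiply $x'$ and $u$ by a further element of $A\setminus\fp$ to arrange that $(x')^2=0$.

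The class $[P',x']\in N_j(\Perf(A))$ maps to the class \eqref{eq:nonzero}, so it is non-zero. By Proposition~\ref{prop:Nil}(a), we conclude that $NK_n(A)\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (a)$\Rightarrow$(b) is Quillen's homotopy invariance theorem; see \cite[\S V.6]{Weibel}. A $K_2$-regular ring is $K_1$-regular by \cite[Corollary~2.1]{Vorst}, so (b) implies (c) with $r=1$ and $s=2$.

Assume now that $A$ is not regular; we show that (c) fails. Choose $\fp$ minimal among the primes for which $A_\fp$ is not regular. Write the completion of $A_\fp$ as $S/(f_1,\ldots,f_c)$, with $S$ a regular local ring and $f_1,\ldots,f_c$ a regular sequence, and with $c$ as small as possible. Then $c\geq 1$, because $A_\fp$ is not regular. Every $f_l$ lies in $\fm_S^2$, since otherwise we could replace $S$ by the regular local ring $S/(f_l)$ and decrease $c$.

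The hypotheses of Theorem~\ref{thm:local} therefore hold with $Q=S/(f_1,\ldots,f_{c-1})$ and $f=f_c$. It follows that $NK_n(A)\neq 0$ either for all odd $n\geq 1$ or for all even $n\geq 2$. So (c) does not hold.
\end{proof}

\section{Proof of Theorem~\ref{thm:groups}}
Here no supports are needed, and the norm element replaces the class $s$ of Lemma~\ref{lem:key}. Put $\Lambda=R[G]$ and $j=n-1\geq 1$. For a $\Lambda$-bimodule $M$ we have
$$\pi_jHH(\Lambda/R;M)\simeq H_j(G;M^{\mathrm{ad}})\,,$$
where $G$ acts on $M^{\mathrm{ad}}$ by conjugation. Taking the coefficient of the identity element is a $G$-equivariant map $\epsilon\colon\Lambda^{\mathrm{ad}}\to R$. Using Proposition~\ref{prop:Nil}(a), (T1) and (T3), we obtain a homomorphism
\begin{equation}\label{eq:groups}
NK_n(\Lambda)\simeq N_j(\Perf(\Lambda))\stackrel{\tr}{\too}\pi_jHH(\Lambda/R;\Lambda)\stackrel{\epsilon_*}{\too}H_j(G;R)\,.
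\end{equation}
We show that it is surjective.

Regard $R$ as a trivial bimodule. The map
$$\nu\colon R\too\Lambda\qquad 1\mapsto\sum_{g\in G}g$$
is a map of bimodules, and $\epsilon\circ\nu=\id$. It is adjoint to a map of right modules $\sigma\colon R\to\RHom_\Lambda(R,\Lambda)$.

Let $z_0\in H_j(G;R)=\pi_j(R\otimes_\Lambda R)$. The left module $R$ is a filtered colimit of perfect complexes. Hence there are $P\in\Perf(\Lambda)$, a map $\alpha\colon P\to R$ and $z\in\pi_j(R\otimes_\Lambda P)$ with $(\id\otimes\alpha)(z)=z_0$. Let $x\in\pi_j\End(P)$ be the image of $z$ under
$$(\alpha^\vee\circ\sigma)\otimes\id\colon R\otimes_\Lambda P\too P^\vee\otimes_\Lambda P\,.$$
The composite map of bimodules $P\otimes_RR\to P\otimes_RP^\vee\to\Lambda$ is $\nu\circ\alpha$. By \eqref{eq:trace} and (T3), the image of $[P,x]$ in $\pi_jHH(\Lambda/R;\Lambda)$ is therefore $\nu_*(z_0)$. Since $\epsilon\circ\nu=\id$, the homomorphism \eqref{eq:groups} sends $[P,x]$ to $z_0$. \qed

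\end{document}
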